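\documentclass[oneside,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hgt}{\operatorname{ht}}

\title[Riemannian manifolds that are not leaves]{Uniform coincidence classes and\\ Riemannian manifolds that are not leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
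  We prove that every connected noncompact smooth manifold of dimension at least $5$ carries a complete Riemannian metric of bounded geometry for which it is not quasi-isometrically homeomorphic to any leaf of any $C^0$ foliation of a closed manifold, whatever the codimension. Such Riemannian manifolds also exist in dimension $4$, and on $\R^n$ with $n\ge5$ the metric can have linear volume growth. Earlier examples required the foliation to have codimension one or to be transversely $C^1$, or restricted the homology of the ambient manifold. The main tool is a $\Z/2$-equivariant \emph{uniform coincidence class} for pairs of pieces of a leaf. It is determined by finitely many local models, and a Borsuk-Ulam argument on products of trees bounds its degree, which is the codimension, from below.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Realization problem for leaves}

A leaf of a smooth foliation of a closed manifold inherits a complete Riemannian metric of bounded geometry, which is unique up to biLipschitz equivalence. Sondow \cite{So} and Sullivan \cite{Su} asked which manifolds occur as leaves. In codimension one, every open surface occurs \cite{CaC}, while some open $3$-manifolds do not \cite{Gh,INTT}. This paper concerns the metric form of the problem: is every complete connected Riemannian manifold of bounded geometry biLipschitz equivalent to a leaf of some foliation of some closed manifold?

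\subsection{Previous obstructions}

A negative answer has been obtained under each of the following restrictions.

\begin{itemize}
  \item The homology of the ambient manifold is restricted. Then averaged characteristic numbers are obstructions, as shown by Phillips and Sullivan \cite{PS} and Januszkiewicz \cite{J}.

  \item The foliation is transversely $C^1$. Attie and Hurder \cite{AH} bounded the number of quasi-isometry types of large pieces of a leaf, and constructed manifolds that violate the bound. Zeghib \cite{Z} gave a $2$-dimensional example.

  \item The codimension is one. The examples of \cite{AH} are not leaves of $C^{2,0}$ foliations of codimension one, and Schweitzer \cite{Sc} found a metric with this property on every connected noncompact manifold of dimension at least $2$.
\end{itemize}

\noindent To our knowledge, no obstruction was known for foliations of codimension at least two with merely continuous holonomy on arbitrary closed manifolds, not even in codimension two. There was also reason to doubt that one exists. \'Alvarez L\'opez and Barral Lij\'o \cite{AB1,AB2} proved that every connected Riemannian manifold of bounded geometry is isometric to a leaf of a compact foliated space, whose transversals can be taken totally disconnected. Thus compactness of the ambient space imposes no condition at all, and an obstruction has to use that the transversals are locally Euclidean. We construct such an obstruction.

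\subsection{Setting for continuous foliations}

A Riemannian manifold has \emph{bounded geometry} if its injectivity radius is positive and each covariant derivative of its curvature, including the $0$-th, is bounded. Such a manifold is complete. A \emph{foliation} will mean a $C^0$ foliation of a closed topological manifold. A leaf $F$ is given its manifold topology and the \emph{plaque distance} $d_F$, the least number of plaques of a fixed finite regular atlas in a chain joining two distinct points. Up to quasi-isometry in the coarse sense, $d_F$ does not depend on the atlas, and it agrees with the Riemannian distance when the leaves carry a transversely continuous Riemannian metric.

\begin{definition}
  A Riemannian manifold $L$ is \emph{boundedly homotopy equivalent} to a leaf $F$ if there are continuous quasi-isometries $f\colon L\to F$ and $g\colon F\to L$ such that $fg$ and $gf$ are homotopic to the identity maps by homotopies whose tracks have uniformly bounded diameter.
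\end{definition}

A homeomorphism which is a quasi-isometry, in particular a biLipschitz diffeomorphism, is a bounded homotopy equivalence. For Riemannian leaves, so is a uniform homotopy equivalence in the sense of \cite{KKT}.

\subsection{Non-leaf theorem}

Our main result is the following.

\begin{theorem}
  [Theorem \ref{main late}]
  \label{main}
  Every connected noncompact smooth manifold of dimension at least $5$ has a Riemannian metric of bounded geometry for which it is not boundedly homotopy equivalent to any leaf of any $C^0$ foliation, of any codimension, of a closed manifold. Every connected noncompact smooth $4$-manifold has such a metric after taking the connected sum with a suitable sequence of closed $4$-manifolds.
\end{theorem}

A single metric thus excludes all codimensions at once. The obstruction is unrelated to volume growth.

\begin{corollary}
  [Corollary \ref{linear late}]
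  For $n\ge5$, there is a metric on $\R^n$ as in Theorem \ref{main} with linear volume growth.
\end{corollary}

\begin{remark}
  The construction uses $n$-manifolds whose fundamental groups are products of arbitrarily many free groups. It does not apply in dimensions $2$ and $3$, and we do not know whether such metrics exist there.
\end{remark}

\subsection{Uniform coincidence class}

Our formulation in terms of local models follows the uniform Lefschetz fixed-point and coincidence theory of Kato, Kishimoto and Tsutaya \cite{KKT}. They measure the failure of a map to avoid the diagonal by an obstruction cocycle with uniform control. The essential step \cite[Section 6]{KKT} is that equicontinuity reduces the infinitely many cells of the problem to finitely many models, which makes the cocycle bounded. We apply a similar reduction to holonomy, keep track of the symmetry of the diagonal, and use the finiteness of the set of models as a bound on a rank.

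In outline, let $X_N$ be the product of $k$ binary trees of depth $N$. For each $k$-tuple $a$ of terminal vertices, our manifold contains a piece modelled on the $2$-skeleton of $X_N$, in which the $k$ coordinate hyperplanes through $a$ are marked by the metric. Suppose that it is a leaf in codimension $q$. Short loops in the pieces bound small discs, so holonomy defines a transverse structure over the whole $k$-dimensional complex $X_N$, even though $k$ may be far larger than the dimension of the leaf. The transverse coincidences between two pieces then define an equivariant cohomology class of degree $q$. It is nonzero on the diagonal, and it vanishes where the markings differ. We show that no such class exists if $q<k$ and the number of local models is independent of $N$.

The last step is in the tradition of the Borsuk-Ulam theorem for maps into manifolds \cite{CF} and of the equivariant diagonal class of Haefliger \cite{H}. Products of free groups were used to bound dimensions from below by Bestvina, Kapovich and Kleiner \cite{BKK}, and chain maps were used in place of continuous maps in nonembeddability arguments by Goaoc, Pat\'ak, Pat\'akov\'a, Tancer and Wagner \cite{GPPTW}. Inserting a sequence of decorations into a metric is the method of \cite{AH,Z,Sc}.

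Section \ref{trees} proves the obstruction on products of trees, and Section \ref{marked} constructs the metric. Section \ref{holonomy} contains uniform estimates for holonomy, which are used in Section \ref{class} to define the uniform coincidence class. Theorem \ref{main} is proved in Section \ref{final}. All chains and cohomology groups have coefficients in $\Z/2$, and $H^*_{\Z/2}$ denotes Borel equivariant cohomology.

\section{Obstruction on products of trees}\label{trees}

In this section, we prove the combinatorial statement behind the lower bound for the codimension.

\subsection{System of models}

Fix $k\ge1$, and put $G=(\Z*\Z)^k$ and $[k]=\{1,\ldots,k\}$. Let $\Theta_N$ be the subtree of the Cayley graph of $\Z*\Z$ spanned by the positive words of length at most $N$. It is a binary tree with root $1$ and $2^N$ terminal vertices. We regard
\[
  X_N=(\Theta_N)^k
\]
as a cube complex whose vertices are elements of $G$. Let $*=(1,\ldots,1)$, and let $A_N$ be the set of $k$-tuples of terminal vertices. For $a\in A_N$, the \emph{marking} of a vertex $v$ is
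\[
  S_a(v)=\{i\in[k]\mid v_i=a_i\}.
\]
We say that $a,b\in A_N$ are \emph{separated} over a cube $c$ if $S_a(v)\ne S_b(v)$ for every vertex $v$ of $c$.

\begin{definition}
  A \emph{system of models} on $X_N$ of complexity at most $C$ consists of:
  \begin{enumerate}
    \item A set $\cM(c)$ with at most $C$ elements for each cube $c$.
    \item Restriction maps $\cM(c)\to\cM(c')$ for faces $c'\subset c$, compatible with composition.
    \item For each $a\in A_N$, elements $\mu_a(c)\in\cM(c)$ compatible with the restriction maps.
  \end{enumerate}
\end{definition}

The \emph{pair complex} $\cP$ of a system of models has one copy $(c,\mu,\mu')$ of the cube $c$ for each $\mu,\mu'\in\cM(c)$, with faces given by restriction. Exchanging $\mu$ and $\mu'$ makes $\cP$ a regular $\Z/2$-CW complex. For each $a\in A_N$, the vertex $e_a=(*,\mu_a(*),\mu_a(*))$ is a fixed point.

\begin{theorem}
  \label{obstruction}
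  Consider a system of models on $X_N$ of complexity at most $C$, where
  \begin{equation}
    \label{N large}
    k\,2^{k-1}C(2N+1)^{k-1}<2^N.
  \end{equation}
  Let $\cP'\subset\cP$ be an invariant subcomplex which contains $(c,\mu_a(c),\mu_b(c))$ whenever $a$ and $b$ are separated over $c$. Then there exists $p\in A_N$ such that the restriction
  \[
    H^q_{\Z/2}(\cP,\cP')\to H^q_{\Z/2}(e_p)
  \]
  is zero for all $q<k$.
\end{theorem}

\subsection{Equivariant chain map}

For $p\in A_N$, let $Q_p\subset X_N$ be the product of the geodesics from $1$ to $p_i$, so that $Q_p\cong[0,N]^k$. Let $Q_p^i$ be the facet on which the $i$-th coordinate is the root. Given a function $\lambda\colon A_N\to\Z/2$, a subset $S\subset[k]$ and a cube $c\subset Q_p$, we define an element of the $\Z/2$-vector space with basis $\cM(c)$ by
\[
  z_S(c)=\sum_{a\in A_N,\ S_a(p)=S}\lambda(a)\,\mu_a(c).
\]

\begin{lemma}
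  \label{linear algebra}
  If \eqref{N large} holds, then there are $\lambda$ and $p$ such that $\lambda(p)=1$ and
  \begin{equation}
    \label{facet}
    z_S(c)=z_{S\cup\{i\}}(c)
  \end{equation}
  for all $i\in[k]$, all $S\subset[k]-\{i\}$ and all cubes $c\subset Q_p^i$.
\end{lemma}

\begin{proof}
  Equation \eqref{facet} says that for each $\mu\in\cM(c)$, the sum of $\lambda$ over the set
  \[
    \{a\in A_N\mid\mu_a(c)=\mu\text{ and }S_a(p)-\{i\}=S\}
  \]
  is zero. Neither this set nor the facet $Q_p^i$ depends on the coordinate $p_i$, and $Q_p^i$ has $(2N+1)^{k-1}$ cubes. Hence imposing \eqref{facet} for all $p\in A_N$ simultaneously amounts to at most
  \[
    k\cdot2^{N(k-1)}\cdot2^{k-1}\cdot(2N+1)^{k-1}\cdot C
  \]
  homogeneous linear equations in the $2^{Nk}$ values of $\lambda$. By \eqref{N large}, there is a nonzero solution, and we take $p$ in its support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
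  Take $\lambda$ and $p$ as in Lemma \ref{linear algebra}. Let $Q=[-N,N]^k$, divided into unit cubes, with the antipodal involution. It is the union of $2^k$ copies of $Q_p$, indexed by the set $S$ of positive coordinates. Thus its cubes are pairs $(c,S)$ with $c\subset Q_p$, where $(c,S)$ is identified with $(c,S\cup\{i\})$ if $c\subset Q_p^i$. The involution sends $(c,S)$ to $(c,[k]-S)$. Identifying $\mu\otimes\mu'$ with the cube $(c,\mu,\mu')$, we define a map of cellular chains
  \[
    \Phi\colon C_*(Q)\to C_*(\cP),\quad(c,S)\mapsto z_S(c)\otimes z_{[k]-S}(c).
  \]
  It is well defined by \eqref{facet}, and it is equivariant. It is a chain map because $z_S(c)$ restricts to $z_S(c')$ on each face $c'$.

  If $(c,S)$ lies in $\partial Q$, then for some $i$, the $i$-th coordinate is constantly $p_i$ on $c$. If $S_a(p)=S$ and $S_b(p)=[k]-S$, then exactly one of $a_i$ and $b_i$ equals $p_i$, so $a$ and $b$ are separated over $c$. Hence $\Phi$ sends $C_*(\partial Q)$ into $C_*(\cP')$. Furthermore, $S_a(p)=[k]$ only for $a=p$, so $z_{[k]}(*)=\mu_p(*)$. By \eqref{facet}, we have $z_S(*)=\mu_p(*)$ for all $S$, and so $\Phi$ sends the origin $0$ to the vertex $e_p$.

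  The equivariant cohomology of a $\Z/2$-CW pair is the hypercohomology of $\Z/2$ with coefficients in its cellular cochain complex, and hence is functorial for equivariant chain maps. Therefore the restriction to $e_p$ factors as
  \[
    H^q_{\Z/2}(\cP,\cP')\xrightarrow{\Phi^*}H^q_{\Z/2}(Q,\partial Q)\to H^q_{\Z/2}(0)=H^q_{\Z/2}(e_p).
  \]
  Since $H^j(Q,\partial Q)=0$ for $j<k$, the middle group vanishes for $q<k$.
\end{proof}

\section{Marked manifolds}\label{marked}

In this section, we encode the markings $S_a$ in Riemannian metrics, show that they are detected by local quasi-isometries, and assemble them into one manifold. We fix $n\ge4$. A \emph{$K$-embedding} is a map $\psi$ satisfying $K^{-1}d(x,y)-K\le d(\psi(x),\psi(y))\le Kd(x,y)+K$, and $G$ is given its word metric.

\subsection{Hairs}

\begin{lemma}
  \label{V}
  For each $k\ge1$, there is a simply-connected Riemannian $n$-manifold $V$ of bounded geometry with a free proper isometric action of $G$ such that:
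  \begin{enumerate}
    \item $V/G$ contains a Euclidean ball of radius $2$.
    \item The orbit maps $G\to V$ are quasi-isometric embeddings, and there is $K_0$ such that each point of $V$ is the image of $1$ under some $K_0$-embedding $G\to V$.
    \item If $n\ge5$, then every compact subset of $V$ has a neighborhood that embeds smoothly in $\R^n$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For $n=4$, take the universal cover of a closed $4$-manifold with fundamental group $G$ and a metric satisfying (1). Then (2) follows from the Milnor-\v{S}varc lemma.

  For $n\ge5$, let $W\subset\R^n$ be a smooth regular neighborhood of a finite $2$-complex with fundamental group $G$. It is a handlebody with handles of index at most $2$. The dual handles have index at least $3$, so the universal cover $\widetilde W$ has connected boundary. Give $W\cup(\partial W\times[0,\infty))$ a metric which satisfies (1) and is a product on the end, and let $V$ be its universal cover. Consider the orbit maps of the points in a compact fundamental domain of $\widetilde W$, and in the product of a compact fundamental domain of $\partial\widetilde W$ with $[0,\infty)$. They are uniformly Lipschitz, as $\partial\widetilde W$ is connected. They satisfy a uniform lower bound by the Milnor-\v{S}varc lemma, as the retraction $V\to\widetilde W$ is equivariant and $1$-Lipschitz. Translating them by $G$ proves (2).

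  The manifold $V$ is diffeomorphic to the interior of $\widetilde W$, so a compact subset lies in the interior of a finite subhandlebody $W'\subset\widetilde W$. The covering map immerses $W'$ in $\R^n$. The spine of $W'$ has dimension at most $2$ and $n\ge5$, so after a small perturbation the immersion is injective on the spine, and hence on a neighborhood of it. Since $W'$ can be shrunk into this neighborhood, (3) follows.
\end{proof}

Lift the Euclidean ball to $V$, let $H$ be the concentric closed unit ball, and fix $o\in\partial H$. For $v\in G$, put $H_v=vH$ and $o_v=vo$. Fix a smooth function $\beta\colon[0,1]\to[0,1]$ which is supported in $(\frac13,\frac23)$ and equals $1$ on an interval. For $0<\delta\le1$, consider the metric
\[
  \frac{dr^2}{(1-(1-\delta)\beta(r))^2}+r^2g_{S^{n-1}}
\]
on the unit ball. We call it a \emph{hair}, and we call the distance from its center to its boundary its \emph{length}. Every length $\ell\ge1$ occurs. If $s$ is the radial arclength, then $dr/ds=1-(1-\delta)\beta(r)$, so the geometry of a hair is bounded independently of its length.

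Let $m\ge2$. Choose a coloring $\kappa$ of $G$ by finitely many colors in which distinct elements at distance at most $m$ have distinct colors. Assign pairwise distinct lengths in $\{m,m^2,m^3,\ldots\}$ to the pairs consisting of a color and a subset of $[k]$.

\begin{definition}
  For $a\in A_N$, the \emph{marked manifold} $V_a=V_{k,m,N,a}$ is obtained from $V$ by replacing $H_v$, for each vertex $v$ of $X_N$, with the hair whose length is assigned to $(\kappa(v),S_a(v))$.
\end{definition}

The \emph{core} of $V_a$ is the complement of the interiors of the hairs, and the \emph{height} $\hgt(y)$ is the distance from $y$ to the core. Points $y,z$ of the same hair satisfy
\begin{equation}
  \label{hair}
  |\hgt(y)-\hgt(z)|\le d(y,z)\le|\hgt(y)-\hgt(z)|+\pi.
\end{equation}
Distances between points of the core are at least those in $V$, and at most $\pi/2$ times as large.

\begin{lemma}
  \label{simply connected}
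  Given $k$, $m$ and $s>0$, there is $s'$ such that for all $N$, $a$ and $v$, every loop in $B_s(o_v)\subset V_a$ is null-homotopic in $B_{s'}(o_v)$.
\end{lemma}

\begin{proof}
  In $V$, the ball $B_s(o)$ lies in a compact connected submanifold. Its fundamental group is finitely generated, and so dies in a larger ball. By equivariance, the statement holds in $V$. The identity map $V\to V_a$ is biLipschitz with a constant depending only on $k$ and $m$.
\end{proof}

\subsection{Rigidity of markings}

\begin{definition}
  A \emph{$(K,R)$-matching} between pointed metric spaces $(Y,x)$ and $(Y',x')$ is a subset $\cR\subset Y\times Y'$ containing $(x,x')$ whose projections contain $B_R(x)$ and $B_R(x')$, and such that
  \[
    d(y',z')\le K(d(y,z)+1)\quad\text{and}\quad d(y,z)\le K(d(y',z')+1)
  \]
  for all $(y,y'),(z,z')\in\cR$. If $(y,y')\in\cR$, we call $y$ and $y'$ \emph{partners}.
\end{definition}

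\begin{lemma}
  \label{rigidity}
  Given $k$ and $K\ge1$, there is $D_0$ with the following property. For every $D_1$, there are $m$ and $R$ such that for all $N$, all $a,b\in A_N$ and all vertices $v$ of $X_N$, if $x\in V_a$ and $x'\in V_b$ lie within distance $D_1$ of $o_v$ and there is a $(K,R)$-matching between $(V_a,x)$ and $(V_b,x')$, then
  \[
    S_a(v)=S_b(v)\quad\text{and}\quad d(x,o_v)\le Kd(x',o_v)+D_0.
  \]
\end{lemma}

\begin{proof}
  The constants $\rho_i$ below depend only on $k$ and $K$. Every point we consider is at a distance from $x$ or $x'$ that is bounded in terms of $k,K,D_1,m$. We choose $R$ last, so large that all these points have partners.

  We first claim that a partner $y'$ of a point $y$ of the core has height at most some $\rho_0$. The group $G$ contains an isometric copy $Y_s$ of the vertex set of a tripod with center $1$ and legs of length $s$. Map $Y_s$ to $V$ by Lemma \ref{V} (2) with $1\mapsto y$, push the image into the core, and pass to partners. We get a $K'$-embedding of $Y_s$ with $1\mapsto y'$, where $K'$ depends only on $k$ and $K$. If $\hgt(y')>K'(s+1)$, then its image lies in one hair, and by \eqref{hair} the height gives a $K''$-embedding $\psi\colon Y_s\to\R$ with $K''=K'+\pi$. There are two endpoints $e_1,e_2$ of $Y_s$ such that $\psi(e_1)$ lies between $\psi(1)$ and $\psi(e_2)$. Some vertex of the leg ending at $e_2$ is then mapped within $2K''$ of $\psi(e_1)$, although its distance from $e_1$ is at least $s$. Hence $s\le3K''^2$, and taking a larger $s$ proves the claim.

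  The claim holds with $a$ and $b$ exchanged as well. Applying it to a nearest point of the core, we obtain for partners $y$ and $y'$
  \begin{equation}
    \label{height}
    \hgt(y)\le K\hgt(y')+\rho_1\quad\text{and}\quad\hgt(y')\le K\hgt(y)+\rho_1,
  \end{equation}
  where $\rho_1=\rho_0+K$. Put $\rho_2=2K^2+\rho_1+1$, and call the set of points of height at least $\rho_2$ in a hair its \emph{upper part}. Partners of such points have height greater than $2K$. The upper part is connected, and points at distance at most $1$ have partners at distance at most $2K$. Hence all partners of the upper part of a hair lie in a single hair.

  Let $H_u\subset V_b$ be the hair that corresponds in this way to $H_v\subset V_a$, and let $\ell'$ and $\ell$ be their respective lengths. Applying \eqref{height} to the center of $H_v$ gives $\ell\le K\ell'+\rho_1$. It also shows that for large $m$, a partner of this center lies in the upper part of $H_u$. So the partners of the upper part of $H_u$ lie in $H_v$, and $\ell'\le K\ell+\rho_1$. As $\ell$ and $\ell'$ are positive powers of $m$, they are equal if $m$ is large. Therefore
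  \[
    \kappa(v)=\kappa(u)\quad\text{and}\quad S_a(v)=S_b(u).
  \]

  Let $z\in H_v$ be the point of height $\rho_2$ on the radius through $o_v\in V_a$, and let $y'$ and $z'$ be partners of $o_v$ and $z$. Then $z'\in H_u$, $\hgt(z')\le K\rho_2+\rho_1$ and $d(y',z')\le K(\rho_2+1)$. By \eqref{hair}, $d(y',o_u)$ is at most some $\rho_3$. Thus in $V_b$,
  \[
    d(o_u,o_v)\le\rho_3+d(y',x')+D_1\le\rho_3+K(D_1+1)+D_1.
  \]
  For large $m$, this implies that $u$ and $v$ are at distance at most $m$ in $G$. They have the same color, so $u=v$ and $S_a(v)=S_b(v)$. Finally,
  \[
    d(x,o_v)\le K(d(x',y')+1)\le Kd(x',o_v)+K(\rho_3+1),
  \]
  and we put $D_0=K(\rho_3+1)$.
\end{proof}

\subsection{Assembling marked manifolds}

Let $\Omega_{k,m,N,a}\subset V_{k,m,N,a}$ be the closed $3N$-neighborhood of the set of points $o_v$, where $v$ ranges over the vertices of $X_N$.

\begin{definition}
  A connected Riemannian $n$-manifold $L$ of bounded geometry is \emph{fully marked} if for each $k$, some constant multiple of the metric of $L$ contains an isometric copy of the Riemannian domain $\Omega_{k,m,N,a}$ for all $m$, $N$ and $a$.
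\end{definition}

In such a copy, the ball $B_N(o_v)$ and the distances between its points are the same in $L$ as in $V_a$.

\begin{proposition}
  \label{existence}
  Let $L_0$ be a connected noncompact smooth $n$-manifold. There are closed $n$-manifolds $\Sigma_1,\Sigma_2,\ldots$ such that the connected sum of $L_0$ with all $\Sigma_j$, along a locally finite family of balls, has a fully marked metric. If $n\ge5$, we can take $\Sigma_j=S^n$, so that $L_0$ itself has a fully marked metric.
\end{proposition}

\begin{proof}
  We say that a family of manifolds has uniformly bounded geometry if its disjoint union has bounded geometry. Fix $k$, and enumerate the pairs $(V_{k,m,N,a},\Omega_{k,m,N,a})$ as $(V^j,\Omega^j)$. The family $\{V^j\}$ has uniformly bounded geometry. Embed the closed $3$-neighborhood of $\Omega^j$ in a closed connected manifold $\Sigma^j$. For $n\ge5$, we take $S^n$ by Lemma \ref{V} (3), and for $n=4$, we take the double of a compact domain of $V$. Choose a metric $g_j$ on $\Sigma^j$ that agrees with the metric of $V^j$ on the $2$-neighborhood of $\Omega^j$. Choose also $\chi_j\colon\Sigma^j\to[0,1]$ which equals $1$ on $\Omega^j$, is supported in its $1$-neighborhood, and has each derivative bounded independently of $j$. Give $\Sigma^j$ the metric
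  \[
    \phi_j^{-2}g_j,\qquad\phi_j=\delta_j+(1-\delta_j)\chi_j,
  \]
  where $0<\delta_j\le1$. This leaves $\Omega^j$ unchanged.

  At a point $x$ of the $\frac32$-neighborhood of $\Omega^j$, use the chart $\xi\mapsto\exp_x(\phi_j(x)\xi)$ defined by $g_j$. On a ball of uniform radius in this chart, $\phi_j/\phi_j(x)$ lies between $\frac12$ and $2$ and has uniformly bounded derivatives. Hence the new metric is uniformly equivalent to the Euclidean one there, and its coefficients have uniformly bounded derivatives, whatever $\delta_j$ is. Outside the $1$-neighborhood, the new metric is $\delta_j^{-2}g_j$. Take $\delta_j$ so small that at the remaining points the injectivity radius is at least $1$ and the derivatives of the curvature of order at most $j$ are bounded by $1$. Then $\{\Sigma^j\}$ has uniformly bounded geometry, and we may assume that $\Sigma^j-\Omega^j$ contains a unit ball.

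  Now scale the $k$-th family up by a constant depending on $k$, so that its injectivity radius is at least $1$ and the derivatives of its curvature of order at most $k$ are bounded by $1$. The union $\{\Sigma_j\}$ of all these families has uniformly bounded geometry. By Greene's theorem \cite{Gr}, every smooth manifold has a metric of bounded geometry. Choose one on $L_0$, and take a sequence of disjoint unit balls tending to infinity. Join the $j$-th ball to the above unit ball of $\Sigma_j$ by making both metrics Euclidean on small concentric balls of a fixed radius and inserting a fixed neck. The result is fully marked.
\end{proof}

\section{Uniform holonomy}\label{holonomy}

In this section, we show that holonomy along short chains of plaques has finitely many models, and that it is trivial on a ball of uniform radius along loops which bound small discs.

\subsection{Chains}

Consider a foliation of codimension $q\ge1$ of a closed manifold $M$. Fix a finite regular atlas $\{U_i\}$ as in \cite[Section 1.2]{CC}. Thus each $U_i$ is the product of an open cube and a transversal $T_i=(-1,1)^q$, its product structure extends to a neighborhood of its closure, and a plaque of $U_i$ meets at most one plaque of $U_j$. Let $\pi_i\colon U_i\to T_i$ be the projection. We have homeomorphisms
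\[
  \gamma_{ji}\colon\pi_i(U_i\cap U_j)\to\pi_j(U_i\cap U_j),
\]
called \emph{generators}, which satisfy $\gamma_{lj}\gamma_{ji}=\gamma_{li}$ on $\pi_i(U_i\cap U_j\cap U_l)$. Choose relatively compact concentric cubes $U_i'\subset U_i$ that still cover $M$, and measure the plaque distance by their plaques. Let $T=\coprod_iT_i$, with a distance $|y-y'|$ that is Euclidean on each $T_i$ and at least $1$ between different components. Put $T_0=\coprod_i\pi_i(\overline{U_i'})$, a compact subset of $T$.

Exhaust the domain of each generator $\gamma$ by compact sets $C_R(\gamma)$ for $R=1,2,\ldots$ such that
\[
  C_R(\gamma)\subset\mathrm{Int}\,C_{R+1}(\gamma),\quad\gamma(C_R(\gamma))=C_R(\gamma^{-1}),\quad\pi_i(\overline{U_i'}\cap\overline{U_j'})\subset C_1(\gamma_{ji}).
\]

\begin{definition}
  An \emph{$R$-chain} of length $l\le R$ from $y_0$ to $y_l$ is a nonempty sequence of generators $\gamma_1,\ldots,\gamma_l$ with points $y_{t-1}\in C_R(\gamma_t)$ and $y_t=\gamma_t(y_{t-1})$. Its \emph{holonomy} is $\gamma_l\cdots\gamma_1$. It is \emph{closed} if $y_l=y_0$.
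\end{definition}

The reverse of an $R$-chain is an $R$-chain, and the concatenation of an $R$-chain and an $R'$-chain is an $(R+R')$-chain.

\begin{lemma}
  \label{equicontinuity}
  For each $R$, only finitely many maps occur as holonomies of $R$-chains. There is $r>0$ such that the generators of any $R$-chain from $y$ form an $(R+1)$-chain from every point of $B_r(y)$, and the holonomies on these balls are uniformly equicontinuous.
\end{lemma}

\begin{proof}
  There are finitely many generators, each $C_{R+1}(\gamma)$ contains a uniform neighborhood of $C_R(\gamma)$, and $\gamma$ is uniformly continuous on $C_{R+1}(\gamma)$. The statement follows by induction on the length.
\end{proof}

Let $F$ be a leaf, and let $T_F\subset T$ be the set of points whose plaques lie in $F$. The \emph{center} of $y\in T_F$ is the center of its plaque.

\begin{lemma}
  \label{Reeb}
  Given $R$ and $R'$, there is $r>0$ with the following property. Consider a closed $R$-chain at $y\in T_F$ such that every loop in the union of its plaques is null-homotopic in the $d_F$-ball of radius $R'$ about the center of $y$. Then its holonomy is the identity on $B_r(y)$.
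\end{lemma}

\begin{proof}
  Since $\pi_i$ is open, $C_R(\gamma_{ji})$ is contained in the image of a compact subset of $U_i\cap U_j$. Hence there are relatively compact concentric cubes $U_i''\subset U_i$ containing $U_i'$, depending only on $R$, such that consecutive plaques of any $R$-chain still meet as plaques of $\{U_i''\}$. Consider all plaques of $\{U_i''\}$ in $F$ that meet the given ball, and let $\mathcal N$ be their nerve. Each is reached from $y$ by a word of bounded length in the generators, so the number of vertices of $\mathcal N$ is bounded in terms of $R'$.

  The chain defines an edge loop in $\mathcal N$. Up to homotopy, it is the image of a loop running through the plaques of the chain under the canonical map from the union of the plaques to $\mathcal N$. It is therefore null-homotopic, and can be reduced to the constant loop by elementary moves across possibly degenerate $2$-simplices. There are finitely many isomorphism types of pairs consisting of $\mathcal N$ and an edge loop of length at most $R$, so the number of moves can be bounded in terms of $R$ and $R'$. All intermediate loops are then $R''$-chains for a uniform $R''$. Each move applies the identity $\gamma_{lj}\gamma_{ji}=\gamma_{li}$ at a point of the compact set $\pi_i(\overline{U_i''}\cap\overline{U_j''}\cap\overline{U_l''})$, and this identity holds on a uniform neighborhood of that set. By Lemma \ref{equicontinuity}, no move changes the holonomy on a ball of uniform radius about $y$.
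\end{proof}

\subsection{Comparison with a Riemannian manifold}

Let $g\colon F\to L$ be a quasi-isometry. For $y\in T_F$, let $\bar y\in L$ be the image of its center. We write $d(y,y')=d(\bar y,\bar y')$, and $d(y,\xi)=d(\bar y,\xi)$ for $\xi\in L$. This should be distinguished from the transverse distance $|y-y'|$.

\begin{lemma}
  \label{chains}
  For all sufficiently large $K$, the following hold.
  \begin{enumerate}
    \item $d(y,\gamma(y))\le K$ for every generator $\gamma$ and every $y\in T_F$ in its domain.
    \item For every $\xi\in L$, there is $y\in T_F\cap T_0$ with $d(y,\xi)\le K$.
    \item For every compact set $T'\subset T$ and every $s$, there is $R$ such that any $y,y'\in T_F\cap T'$ with $d(y,y')\le s$ are joined by an $R$-chain of length at most $K(d(y,y')+1)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The straight segments in the plaques of $\{U_i\}$ form an equicontinuous family of paths in $M$. By using a Lebesgue number of $\{U_i'\}$, we see that these plaques have bounded $d_F$-diameter. This gives (1) and (2). For (3), join the centers of $y$ and $y'$ by a shortest chain of plaques of $\{U_i'\}$. Its length is bounded linearly in $d(y,y')$, and its steps take place in the sets $C_1(\gamma)$. We add one step at each end. If $y\in T_i$ and the first plaque belongs to $U_j'$, then $y$ lies in the set of points of $T'\cap T_i$ whose centers are in $\overline{U_j'}$. This is a compact subset of the domain of $\gamma_{ji}$ depending only on $T'$. The same applies to $y'$.
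\end{proof}

\section{Uniform coincidence class}\label{class}

In this section, we suppose that a fully marked manifold $L$ is boundedly homotopy equivalent to a leaf $F$ of a foliation of codimension $q\ge1$, by maps $f\colon L\to F$ and $g\colon F\to L$. We prove the following.

\begin{theorem}
  \label{coincidence}
  For each $k$, there is $C$ such that for all sufficiently large $N$, there are a system of models on $X_N$ of complexity at most $C$, a subcomplex $\cP'\subset\cP$ as in Theorem \ref{obstruction}, and a class
  \[
    \mathfrak{c}\in H^q_{\Z/2}(\cP,\cP')
  \]
  whose restriction to $e_a$ is nonzero for every $a\in A_N$.
\end{theorem}

We call $\mathfrak c$ the \emph{uniform coincidence class}.

\subsection{Nearby plaques}

Fix $k$, and rescale $L$ so that it contains the domains $\Omega_{k,m,N,a}$ isometrically. We choose constants in the following order.

\begin{enumerate}
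  \item Take $K\ge1$ as in Lemma \ref{chains}, so large that $d(o_v,o_{v'})\le K$ in every $V_a$ whenever $v$ and $v'$ are vertices of a common cube.
  \item Put $K_1=5K^3$, and let $D_0$ be given by Lemma \ref{rigidity} for $K_1$.
  \item Put $D=K_1K+D_0$ and $D_1=D+K+K^2(D+3K+1)$.
  \item Let $m$ and $R_1$ be the two constants given by Lemma \ref{rigidity} for $K_1$ and $D_1$.
\end{enumerate}

\noindent We also fix a compact neighborhood $T^+$ of $T_0$ in $T$. From now on, $m$ is fixed, every statement is made for all sufficiently large $N$, and every constant is independent of $N$, of $a,b\in A_N$, and of the vertices of $X_N$.

Let $o_v^a\in L$ be the point $o_v$ in the copy of $\Omega_{k,m,N,a}$. Choose $x_a(v)\in T_F\cap T_0$ with $d(x_a(v),o_v^a)\le K$.

\begin{lemma}
  \label{trivial holonomy}
  For each $R$, there is $r>0$ such that if $y\in T_F$ satisfies $d(y,o_v^a)\le D_1$, then any two $R$-chains from $y$ with the same endpoint have the same holonomy on $B_r(y)$.
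\end{lemma}

\begin{proof}
  The two chains form a closed $2R$-chain. If $\alpha$ is a loop in the union of its plaques, then $g\alpha$ lies in a ball of uniform radius about $o_v^a$. For large $N$, Lemma \ref{simply connected} contracts $g\alpha$ in another such ball. Applying $f$ and the homotopy between $fg$ and the identity, we contract $\alpha$ in a $d_F$-ball of uniform radius about the center of $y$. The statement now follows from Lemma \ref{Reeb}.
\end{proof}

The next lemma improves the bound $D_1$ to the smaller bound $D$. This gap ensures that no coincidence is lost when we pass from one vertex to an adjacent one.

\begin{lemma}
  \label{gap}
  There is $\eta>0$ such that if $y\in T_F\cap T^+$ satisfies $d(y,o_v^a)\le D_1$ and $|y-x_b(v)|<\eta$, then
  \[
    S_a(v)=S_b(v)\quad\text{and}\quad d(y,o_v^a)\le D.
  \]
\end{lemma}

\begin{proof}
  Put $y'=x_b(v)$. By Lemma \ref{chains}, there is a uniform $R$ such that every point of $B_{R_1}(\bar y)$ is within distance $K$ of the endpoint of an $R$-chain from $y$, and likewise for $y'$. We may assume that the identity generator is an $R$-chain at every point of $T^+$. For small $\eta$, the generators of an $R$-chain from either $y$ or $y'$ form an $(R+1)$-chain from both. Let $\cR_0$ be the set of pairs $(h(y),h(y'))$, where $h$ ranges over the holonomies of these chains.

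  Let $(z_1,z_1'),(z_2,z_2')\in\cR_0$. The points $z_1$ and $z_2$ lie in a compact set depending only on $R$, and $d(z_1,z_2)\le2KR$. Hence they are joined by an $R'$-chain of length at most $K(d(z_1,z_2)+1)$, with $R'$ uniform. We now have two chains from $y$ to $z_2$, one of which passes through $z_1$. For small $\eta$, their holonomies agree at $y'$ by Lemma \ref{trivial holonomy}. So the generators of the chain from $z_1$ to $z_2$ carry $z_1'$ to $z_2'$, and
  \[
    d(z_1',z_2')\le K^2(d(z_1,z_2)+1).
  \]
  The same argument applies with $y$ and $y'$ exchanged. Therefore
  \[
    \cR=\{(\xi,\xi')\in L\times L\mid d(z,\xi)\le K\text{ and }d(z',\xi')\le K\text{ for some }(z,z')\in\cR_0\}
  \]
  is a $(K_1,R_1)$-matching between $(L,\bar y)$ and $(L,\bar y')$. Its projections lie in balls of uniform radius about $o_v^a$ and $o_v^b$, so for large $N$ it is a matching between $(V_a,\bar y)$ and $(V_b,\bar y')$. Since $d(y',o_v^b)\le K$, Lemma \ref{rigidity} gives the statement.
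\end{proof}

\subsection{Coincidence sets}

By Lemma \ref{chains}, there is $R_0$ such that any $y,z\in T_F\cap T^+$ with $d(y,z)\le2D_1$ are joined by an $R_0$-chain of length at most $K(d(y,z)+1)$. Choose one from $y$ to $z$, and denote its holonomy by $h_{z,y}$. Put
\[
  Y_a(v)=\{y\in T_F\cap T^+\mid d(y,o_v^a)\le D\}.
\]
This set contains $x_a(v)$. It is finite, since its elements are images of $x_a(v)$ under holonomies of $R_0$-chains. For small neighborhoods $O$ of $x_a(v)$ and $O'$ of $x_b(v)$, let $\cG_{ab}(v;O,O')$ be the collection, with multiplicities, of the nonempty sets among
\[
  \Gamma_y=\{(\xi,\xi')\in O\times O'\mid h_{y,x_a(v)}(\xi)=\xi'\}\qquad(y\in Y_a(v)).
\]

\begin{lemma}
  \label{graphs}
  There is $\epsilon>0$ such that the following hold for neighborhoods $O$ of $x_a(v)$ and $O'$ of $x_b(v)$ of diameter less than $\epsilon$.
  \begin{enumerate}
    \item If $S_a(v)\ne S_b(v)$, then $\cG_{ab}(v;O,O')$ is empty.
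    \item Exchanging the two factors carries $\cG_{ab}(v;O,O')$ to $\cG_{ba}(v;O',O)$.
    \item Let $v$ and $v'$ be vertices of a common cube, and put $\tau_a=h_{x_a(v'),x_a(v)}$ and $\tau_b=h_{x_b(v'),x_b(v)}$. Then $\tau_a\times\tau_b$ carries $\cG_{ab}(v;O,O')$ to $\cG_{ab}(v';\tau_a(O),\tau_b(O'))$.
  \end{en-umerate}
\end{lemma}

\begin{proof}
  We call two points of $T$ \emph{close} if their transverse distance is bounded by a uniform quantity that tends to $0$ with $\epsilon$. All chains below are $(2R_0+2)$-chains. By Lemma \ref{equicontinuity}, their holonomies preserve closeness. We take $\epsilon$ so small that Lemmas \ref{trivial holonomy} and \ref{gap} apply to the close points that occur, and that those close to $T_0$ lie in $T^+$. If $\Gamma_y$ is nonempty, then $y$ is close to $x_b(v)$, so (1) follows from Lemma \ref{gap}.

  For (2), suppose that $\Gamma_y\ne\emptyset$, and write $h=h_{y,x_a(v)}$. The generators of the reversed chain form a chain from $x_b(v)$ to $y^*=h^{-1}(x_b(v))$. The point $y^*\in T_F$ is close to $x_a(v)$, and
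  \[
    d(y^*,o_v^b)\le K^2(D+K+1)+K\le D_1.
  \]
  By Lemma \ref{gap} with $a$ and $b$ exchanged, $y^*\in Y_b(v)$. By Lemma \ref{trivial holonomy}, $h_{y^*,x_b(v)}=h^{-1}$ on a ball of uniform radius about $x_b(v)$, which contains $O'$ and $y$. Hence $\Gamma_{y^*}$ is obtained from $\Gamma_y$ by exchanging the factors, and $y^{**}=y$. By symmetry, $y\mapsto y^*$ is a bijection between the indices of the two collections.

  For (3), let $y\in Y_a(v)$ be close to $x_b(v)$, and put $z=\tau_b(y)$. Then $z\in T_F$ is close to $x_b(v')$. The chain defining $\tau_b$ has length at most $K(3K+1)$, so
  \[
    d(z,o_{v'}^a)\le K^2(3K+1)+D+K\le D_1.
  \]
  By Lemma \ref{gap}, $z\in Y_a(v')$. Comparing two chains from $x_a(v)$ to $z$ by Lemma \ref{trivial holonomy}, we get
  \[
    h_{z,x_a(v')}\circ\tau_a=\tau_b\circ h_{y,x_a(v)}\quad\text{on }O.
  \]
  Since $\tau_b$ is injective, $\Gamma_z=(\tau_a\times\tau_b)(\Gamma_y)$, and distinct $y$ give distinct $z$. Conversely, if $z\in Y_a(v')$ and $\Gamma_z\ne\emptyset$, then $z$ is close to $x_b(v')$. The point $y=\tau_b^{-1}(z)$ is close to $x_b(v)$, and it belongs to $Y_a(v)$ by the same estimate and Lemma \ref{gap}. Thus every nonempty $\Gamma_z$ arises in this way.
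\end{proof}

\subsection{Finitely many models}

Choose a vertex $v_c$ of each cube $c$ of $X_N$, and put $x_a(c)=x_a(v_c)$. For a proper face $c'\subset c$, put $\tau_a(c,c')=h_{x_a(c),x_a(c')}$. Let $\epsilon$ be as in Lemma \ref{graphs}. By Lemma \ref{trivial holonomy}, after decreasing $\epsilon$, we may assume that $h_{x_a(v),x_a(v)}$ is the identity on $B_\epsilon(x_a(v))$, and that
\begin{equation}
  \label{cocycle}
  \tau_a(c,c')\circ\tau_a(c',c'')=\tau_a(c,c'')\quad\text{on }B_\epsilon(x_a(c''))
\end{equation}
whenever $c''\subsetneq c'\subsetneq c$.

\begin{lemma}
  \label{balls}
  There is a finite family $\mathcal O$ of Euclidean open balls in $T$ of diameter less than $\epsilon$, independent of $N$, and there are $O_a(c)\in\mathcal O$ such that $x_a(c)\in O_a(c)$ and $\tau_a(c,c')(O_a(c'))\subset O_a(c)$ for $c'\subsetneq c$.
\end{lemma}

\begin{proof}
  Take $r_k<\epsilon/4$ so small that the $2r_k$-neighborhood of $T_0$ lies in $T^+$. By Lemma \ref{equicontinuity}, there are $r_k>r_{k-1}>\cdots>r_0>0$ such that the holonomy of any $R_0$-chain from $y$ to $z$ maps $B_{3r_{j-1}}(y)$ into $B_{r_j}(z)$. Let $\mathcal O$ consist of the balls of radius $2r_j$ about the points of a finite $r_j$-net in $T_0$, for $j=0,\ldots,k$. If $\dim c=j$, let $O_a(c)$ be such a ball whose center is within $r_j$ of $x_a(c)$. Then $B_{r_j}(x_a(c))\subset O_a(c)\subset B_{3r_j}(x_a(c))$, and the statement follows.
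\end{proof}

We define the model $\mu_a(c)$ to be the following data:

\begin{enumerate}
  \item The balls $O_a(c')$ for all faces $c'\subset c$.
  \item The maps $\tau_a(c',c'')\colon O_a(c'')\to O_a(c')$ for all $c''\subsetneq c'\subset c$.
  \item For each face $c'\subset c$, the set of maps $h_{y,x_a(c')}\colon O_a(c')\to T$ with $y\in Y_a(v_{c'})$.
\end{enumerate}

\noindent In (3), distinct $y$ give distinct maps, as is seen by evaluating at $x_a(c')$. Put $\cM(c)=\{\mu_a(c)\mid a\in A_N\}$, with the evident restriction maps. Every ball in a model belongs to $\mathcal O$, and every map is the restriction of one of the finitely many holonomies of $R_0$-chains. Hence we obtain a system of models whose complexity is bounded by a constant $C$ independent of $N$.

\begin{proof}[Proof of Theorem \ref{coincidence}]
  Let $e=(c,\mu_a(c),\mu_b(c))$ be a cube of the pair complex $\cP$. Put $O_e=O_a(c)\times O_b(c)$, a contractible manifold of dimension $2q$. The collection $\cG_e=\cG_{ab}(v_c;O_a(c),O_b(c))$ depends only on $e$. Its members are closed subsets of $O_e$ homeomorphic to open subsets of $\R^q$. Let $Z_e$ be their union, which has dimension at most $q$. We use Poincar\'e duality with closed supports \cite[Section V.9]{B},
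  \[
    H^j(O_e,O_e-Z_e)\cong H^{\mathrm{BM}}_{2q-j}(Z_e),
  \]
  where the right side is Borel-Moore homology. It is natural for open embeddings, and it shows that
  \begin{equation}
    \label{vanishing}
    H^j(O_e,O_e-Z_e)=0\quad\text{for }j<q.
  \end{equation}
  Let $u_e\in H^q(O_e,O_e-Z_e)$ be dual to the sum of the fundamental classes of the members of $\cG_e$.

  For a proper face $e'$ of $e$ lying over $c'$, we have the open embedding $\tau_a(c,c')\times\tau_b(c,c')\colon O_{e'}\to O_e$, which depends only on $e$ and $e'$. By \eqref{cocycle}, these maps make $e\mapsto O_e$ a functor on the face poset of $\cP$. By Lemma \ref{graphs} (3), the preimage of $Z_e$ is $Z_{e'}$, and $u_e$ pulls back to $u_{e'}$. By Lemma \ref{graphs} (2), exchanging the factors defines an involution of this diagram, covering the involution of $\cP$, which respects the sets $Z_e$ and the classes $u_e$. Consequently, the cubes with $Z_e=\emptyset$ form an invariant subcomplex $\cP'$. By Lemma \ref{graphs} (1), it contains $(c,\mu_a(c),\mu_b(c))$ whenever $a$ and $b$ are separated over $c$.

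  Form the homotopy colimits
  \[
    E=\operatorname*{hocolim}_{e\in\cP}O_e,\qquad E_0=\operatorname*{hocolim}_{e\in\cP}\,(O_e-Z_e),\qquad E'=\operatorname*{hocolim}_{e\in\cP'}O_e.
  \]
  These are $\Z/2$-spaces with $E'\subset E_0\subset E$. Since each $O_e$ is contractible, the equivariant projection $(E,E')\to(\cP,\cP')$ is a weak homotopy equivalence of pairs, and so induces an isomorphism in Borel cohomology. The skeletal filtration of the nerve of the face poset gives the spectral sequence \cite[Chapter XII]{BK}
  \[
    E_2^{s,t}={\varprojlim_e}^{s}\,H^t(O_e,O_e-Z_e)\quad\Longrightarrow\quad H^{s+t}(E,E_0).
  \]
  By \eqref{vanishing}, we have $H^j(E,E_0)=0$ for $j<q$ and $H^q(E,E_0)=\varprojlim_eH^q(O_e,O_e-Z_e)$. The spectral sequence of the Borel construction then gives
  \[
    H^q_{\Z/2}(E,E_0)\cong\Bigl(\varprojlim_eH^q(O_e,O_e-Z_e)\Bigr)^{\Z/2}.
  \]
  Let $u$ be the equivariant class corresponding to the family $\{u_e\}$. We define $\mathfrak c$ to be its image in $H^q_{\Z/2}(E,E')\cong H^q_{\Z/2}(\cP,\cP')$.

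  It remains to restrict $\mathfrak c$ to $e=e_a$. Put $x=x_a(*)$. The restriction equals that of $u$ to the fixed point $(x,x)\in O_e\subset E$. A member $\Gamma_y$ of $\cG_e$ contains $(x,x)$ only if $y=x$, and $\Gamma_x$ is the diagonal $\Delta$. Hence for a small ball $U$ about $x$, the class $u_e$ restricts to the Thom class in $H^q(U\times U,U\times U-\Delta)$. This pair has no cohomology below degree $q$, so the Thom class has a unique equivariant lift, and $u$ restricts to the equivariant Thom class. The involution acts on the normal bundle of $\Delta$ by $-1$. Therefore the restriction of $u$ to $(x,x)$ is the top Stiefel-Whitney class $w^q$ of the sum of $q$ tautological line bundles over $\R P^\infty$. It is nonzero in $H^*_{\Z/2}(e_a)=\Z/2[w]$.
\end{proof}

\section{Non-leaf theorem}\label{final}

In this section, we combine the preceding results.

\begin{theorem}
  \label{main late}
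  A fully marked manifold is not boundedly homotopy equivalent to any leaf of any $C^0$ foliation of a closed manifold. In particular, Theorem \ref{main} holds.
\end{theorem}

\begin{proof}
  Suppose that a fully marked manifold $L$ is boundedly homotopy equivalent to a leaf of a foliation of codimension $q$. Since $L$ is unbounded, the leaf is noncompact, so $q\ge1$. Apply Theorem \ref{coincidence} with $k=q+1$. As $C$ is independent of $N$, we can take $N$ so large that \eqref{N large} also holds. Then $\mathfrak c$ has nonzero restriction to every vertex $e_a$, while by Theorem \ref{obstruction} its restriction to some $e_p$ is zero. This contradiction proves the first statement. Theorem \ref{main} follows by Proposition \ref{existence}.
\end{proof}

\begin{corollary}
  \label{linear late}
  For $n\ge5$, there is a metric of bounded geometry and linear volume growth on $\R^n$ for which it is not boundedly homotopy equivalent to any leaf of any $C^0$ foliation of a closed manifold.
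\end{corollary}

\begin{proof}
  In the proof of Proposition \ref{existence}, give $L_0=\R^n$ a metric with a cylindrical end. Attach $\Sigma_j$ at a distance from the origin exceeding the total volume of $\Sigma_1,\ldots,\Sigma_j$. A ball of radius $s$ about the origin then meets a part of the cylinder of length $O(s)$, and spheres of total volume $O(s)$. Now apply Theorem \ref{main late}.
\end{proof}

\begin{remark}
  By \cite{AB2}, a fully marked manifold is isometric to a leaf of a compact foliated space with totally disconnected transversals. The proof of Theorem \ref{coincidence} uses two properties of the transversals of a foliation: the sets $O_e$ are contractible, and the diagonal has a Thom class in a finite degree. The first of these fails for the foliated spaces of \cite{AB2}.
\end{remark}

\end{document}
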